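\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sm}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\pagestyle{plain}
\title{Horospherically invariant measures and regular covers of tame hyperbolic 3-manifolds}
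\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-trivial normal subgroup of a Zariski dense finitely generated Kleinian group $\Gamma_0$. We prove that if $\Gamma_0/\Gamma$ satisfies a law, for example if it is solvable, then every ergodic horospherically invariant Radon measure on $\PSL_2(\C)/\Gamma$ is carried by a closed orbit or is quasi-invariant under the diagonal subgroup. The case $\Gamma=\Gamma_0$ is a theorem of Landesberg. The condition on the deck group can be dropped if and only if $\Gamma_0$ is geometrically finite. Indeed, every geometrically infinite $\Gamma_0$ has a regular cover with an ergodic measure which vanishes on every orbit and is singular to all its diagonal translates. Given a Cannon--Thurston map, the cover can be chosen amenable.
\end{abstract}

\maketitle

\section{Introduction}

Write $G=\PSL_2(\C)$ and consider the subgroups
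\[
U=\left\{\begin{pmatrix}1&z\\&1\end{pmatrix}\right\},\quad
A=\left\{a_t=\begin{pmatrix}e^{t/2}&\\&e^{-t/2}\end{pmatrix}\right\},\quad
M=\left\{\begin{pmatrix}e^{i\vartheta}&\\&e^{-i\vartheta}\end{pmatrix}\right\}.
\]
The normalizer of the horospherical group $U$ is $MAU$. This paper concerns the $U$-ergodic invariant Radon measures (e.i.r.m.) on $G/\Gamma$, for $\Gamma<G$ discrete.

The finite ones are homogeneous \cite{Ratner}. If $\Gamma$ is Zariski dense and geometrically finite, then up to scaling just one e.i.r.m.\ is not carried by a closed orbit \cite{Burger,Roblin,Winter}. Infinite abelian covers of compact manifolds have a continuum of such measures \cite{BL}. The form of rigidity which survives there is quasi-invariance under $MA$, which reduces the classification to that of conformal measures on the sphere. Results of this kind were obtained by Sarig \cite{Sarig04,Sarig10}, Ledrappier \cite{Led} and Oh and Pan \cite{OP}.

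In dimension three there are two broad theorems, neither of which contains the other. Landesberg and Lindenstrauss \cite{LL} proved rigidity for all non-trivial normal subgroups of Zariski dense geometrically finite groups. Landesberg \cite{Lan} proved it for all Zariski dense finitely generated groups, using the Tameness Theorem \cite{Agol,CG}. Some hypothesis is needed: Dal'Bo, Farre, Landesberg and Minsky \cite{DFLM} have built surfaces of infinite type with conservative horocycle invariant Radon measures that are singular under the geodesic flow.

The evident common generalization of \cite{LL} and \cite{Lan} would be rigidity for all non-trivial normal subgroups of Zariski dense finitely generated groups. We prove this under an algebraic condition on the deck group, which includes both theorems. We then show that without such a condition it is false over \emph{every} geometrically infinite base.

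\subsection{Statement of the main theorems}
Let $\Gamma_0<G$ be a Zariski dense finitely generated Kleinian group with limit set $\Lambda$, and let $1\neq\Gamma\lhd\Gamma_0$. A $U$-e.i.r.m.\ on $G/\Gamma$ is \emph{trivial} if it is carried by one $U$-orbit, based either outside $\Lambda$ or at a parabolic fixed point of $\Gamma_0$. These are the exceptions allowed in \cite{LL} and, for $\Gamma=\Gamma_0$, in \cite{Lan}. We call $\Gamma\lhd\Gamma_0$ \emph{rigid} if all non-trivial $U$-e.i.r.m.\ on $G/\Gamma$ are $MA$-quasi-invariant.

A group \emph{satisfies a law} if some non-trivial word in a free group vanishes identically on it. Virtually solvable groups and groups of finite exponent are examples. A \emph{degenerate end subgroup} of $\Gamma_0$ is a subgroup carried by a geometrically infinite end; see \S\ref{sec:ends}.

\begin{thm}\label{thm:law}
Let $\Gamma_0<G$ be a Zariski dense finitely generated Kleinian group and let $1\ne\Gamma\lhd\Gamma_0$. Suppose that $\Gamma_0/\Gamma$ satisfies a law, or merely that the image in $\Gamma_0/\Gamma$ of each degenerate end subgroup does. Then every non-trivial $U$-e.i.r.m.\ on $G/\Gamma$ is $MA$-quasi-invariant.
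\end{thm}

For $\Gamma=\Gamma_0$ this is the main theorem of \cite{Lan}. For geometrically finite $\Gamma_0$ the weaker hypothesis is empty, and we get the theorem of \cite{LL} in dimension three. Most of the paper is devoted to the following converse.

\begin{thm}\label{thm:exotic}
Let $\Gamma_0<G$ be any finitely generated, geometrically infinite Kleinian group.
\begin{enumerate}
\item There are $1\neq\Gamma\lhd\Gamma_0$ and a $U$-e.i.r.m.\ on $G/\Gamma$ which gives zero mass to every $U$-orbit, and whose support is a $U$-minimal set with pairwise disjoint $MA$-translates.
\item If $\Gamma_0$ admits a Cannon--Thurston map, then in addition $\Gamma_0/\Gamma$ can be taken virtually (locally finite)-by-abelian, hence amenable.
\end{enumerate}
\end{thm}

Cannon--Thurston maps (see \S\ref{sub:two}) exist if $\Gamma_0$ has no parabolics \cite{Mj}, and also if its relative ends are incompressible \cite{DM}. Mj's theorem \cite{Mj} applies to every finitely generated group once bi-Lipschitz models of the ends are available. In the remaining case these models are in the manuscript \cite{Bow}, and for this reason alone we list the map as a hypothesis.

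\begin{cor}
A Zariski dense finitely generated Kleinian group is geometrically finite if and only if all its non-trivial normal subgroups are rigid.
\end{cor}

One may instead fix the deck group and vary the base.

\begin{thm}\label{thm:free}
Let $Q$ be a finitely generated group with a non-abelian free subgroup. Then $Q\cong\Gamma_0/\Gamma$ for some Zariski dense finitely generated Kleinian group $\Gamma_0$ and some non-rigid $1\ne\Gamma\lhd\Gamma_0$.
\end{thm}

Together with Theorem \ref{thm:law} and the Tits alternative \cite{Tits}, this gives:

\begin{cor}
Let $Q$ be a finitely generated linear group. All pairs $\Gamma\lhd\Gamma_0$ as above with $\Gamma_0/\Gamma\cong Q$ are rigid if and only if $Q$ is virtually solvable.
\end{cor}

\begin{rem}
If a group satisfies no law, its two-generator subgroups accumulate on the free group in the space of marked groups. So among conditions on the deck group which pass to subgroups and to limits, satisfying a law is the weakest that forces rigidity. We do not classify the individual deck groups which have neither a law nor a non-abelian free subgroup. By Theorem \ref{thm:exotic}, rigidity fails for some of them.
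\end{rem}

\subsection{$MA$-quasi-invariance and its failure}
For $x=g\Gamma$, let $\Xi_x$ be the set of limits of sequences $\gamma_j\in a_{-t_j}g\Gamma g^{-1}a_{t_j}$ with $t_j\to\infty$. We use the following criterion, stated in this form in \cite{Lan}.

\begin{thm}[Landesberg--Lindenstrauss \cite{LL}]\label{thm:LL}
Let $\Gamma<G$ be discrete and let $\mu$ be a $U$-e.i.r.m.\ on $G/\Gamma$. If $\Xi_x$ contains a Zariski dense subgroup for $\mu$-almost every $x$, then $\mu$ is $MA$-quasi-invariant.
\end{thm}

Theorem \ref{thm:law} follows quickly from this criterion and Landesberg's analysis of geometric limits, because a law passes to such limits.

For Theorem \ref{thm:exotic} we impose relations on $\Gamma_0$ in stages. At each stage the cover is Gromov hyperbolic and has large injectivity radius far out in the ends. This makes every horosphere based at a non-conical, non-parabolic limit point closed. A relation $w^{2n}=1$, with $w$ deep in a degenerate end, then gives a geodesic ray two routes, along $w^n$ and along $w^{-n}$, of almost equal length and holonomy. Each sheet of the horosphere splits into two nearby sheets, and repeating this produces a Cantor set. The idea of offering a ray a sequence of almost equally efficient routes is borrowed from \cite{DFLM}, where the surface is built for the purpose. To make the deck group amenable we interleave further relations, modelled on the amenable lacunary hyperbolic groups of Ol'shanskii, Osin and Sapir \cite{OOS}.

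\subsection{Measures on the space of horospheres}
Let $V=(\C^2\sm\{0\})/\pm1$, with the Euclidean norm and the quotient metric. The map $g\mapsto g^{-1}e_1$ identifies $U\backslash G$ with $V$. Under the usual duality, $U$-e.i.r.m.\ on $G/\Gamma$ correspond to $\Gamma$-ergodic invariant Radon measures on $V$, and $MA$ acts by scalars. The horosphere of $v\in V$ is based at $[v]\in\mathbb P^1(\C)=\partial\HH$. If $o\in\HH$ is the point fixed by $\SU(2)$, then
\begin{equation}\label{eq:bus}
2\log\frac{\|g^{-1}v\|}{\|v\|}=\lim_{y\to[v]}\big(d(go,y)-d(o,y)\big)\qquad(g\in G).
\end{equation}
We write $\rho_v$ for the geodesic ray from $o$ to $[v]$.

\subsection{Structure of the paper}
In \S\ref{sec:ends} we recall the geometry of ends and prove Theorem \ref{thm:law}. The small cancellation estimates we need are proved in \S\ref{sec:fill}. The two parts of Theorem \ref{thm:exotic} occupy \S\ref{sec:exotic} and \S\ref{sec:amenable}, and Theorem \ref{thm:free} is proved in \S\ref{sec:free}.

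\section{Degenerate ends and the proof of Theorem \ref{thm:law}}\label{sec:ends}

\subsection{Geometric limits}
Fix a torsion-free normal subgroup $\Gamma_1$ of finite index in $\Gamma_0$. The non-cuspidal part of $\HH/\Gamma_1$ is the union of a relative compact core and finitely many relative ends. A relative end $E$ is \emph{degenerate} if its intersection with the convex core is unbounded. The degenerate end subgroups are the conjugates of the images of $\pi_1(E)\to\Gamma_1$ for such $E$. Satisfying a law is a commensurability invariant, so the choice of $\Gamma_1$ does not affect Theorem \ref{thm:law}.

Call a point of $\Lambda$ \emph{escaping} if it is neither conical nor parabolic, and call $v\in V$ escaping if $[v]$ is. Such points have trivial stabilizer in $\Gamma_1$. They exist whenever $\Gamma_0$ is geometrically infinite \cite{Bishop}. Apart from its last assertion, the next lemma is the key step of \cite{Lan}.

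\begin{lemma}\label{lem:limit}
Let $h\in G$, with $h\infty$ escaping. There are $t_j\to\infty$ such that, with $h_j=ha_{t_j}$, the groups $h_j^{-1}\Gamma_1h_j$ converge geometrically to a discrete group $\Sigma$ with limit set $\partial\HH$. Moreover $h_j^{-1}\Delta_jh_j\to\Sigma$ for suitable conjugates $\Delta_j$ of one degenerate end subgroup.
\end{lemma}

\begin{proof}
Replacing $h$ by $hu$ with $u\in U$ does not change the limits. So we may assume that the projection $x_t$ of $ha_to$ to $\HH/\Gamma_1$ lies in the convex core. This ray leaves every compact set. It cannot remain in one component of the thin part, since Margulis tubes are bounded and $h\infty$ is not parabolic. Choose $t_j\to\infty$ with $x_{t_j}$ in the thick part. Along a subsequence the groups converge to a discrete group $\Sigma$, and all $x_{t_j}$ lie in one degenerate end $E$.

By Ahlfors' finiteness theorem, the boundary of the convex core meets each bounded neighborhood of the non-cuspidal part in a bounded set. Hence, for every $r$, the $r$-ball about $x_{t_j}$ eventually lies in the convex core. The injectivity radius is bounded above there, by tameness and \cite[Corollary A]{Canary}. It is therefore bounded above on all of $\HH/\Sigma$, so $\Sigma$ has no domain of discontinuity.

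A loop of bounded length at $x_{t_j}$ can be pushed out of the cusps keeping its length bounded, and for large $j$ it then lies in $E$. So we may let $\Delta_j$ be the image of $\pi_1(E,x_{t_j})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:law}}
Regard the measure as a $\Gamma$-ergodic measure on $V$. By ergodicity, almost all base points are of the same kind: outside $\Lambda$, parabolic, conical, or escaping.

Outside $\Lambda$ the action is properly discontinuous. There are countably many parabolic points, and the stabilizer of each acts on the corresponding line through a finite group. In these two cases the measure is carried by one orbit, and is trivial.

For the other cases, note that a non-trivial normal subgroup of a Zariski dense subgroup of $G$ is Zariski dense, since $G$ is simple. Let $x=g\Gamma$ and $h=g^{-1}$. If $h\infty$ is conical, then $a_{-t_j}g\gamma_j\to g'$ for some $t_j\to\infty$, $\gamma_j\in\Gamma_0$ and $g'\in G$. By normality, $\Xi_x$ contains the Zariski dense group $g'\Gamma g'^{-1}$.

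If $h\infty$ is escaping, apply Lemma \ref{lem:limit}. Let $\omega$ be a law for the image of the end subgroup, so that the verbal subgroups $\omega(\Delta_j)$ lie in $\Gamma$. Any finite product of values of $\omega^{\pm1}$ on $\Sigma$ is a limit of such products on $h_j^{-1}\Delta_jh_j$. Thus $\omega(\Sigma)\subset\Xi_x$. The group $\omega(\Sigma)$ is normal in the Zariski dense group $\Sigma$. It is non-trivial because $\Sigma$ contains a non-abelian free group. So it is Zariski dense.

In both cases Theorem \ref{thm:LL} applies. \qed

\section{Fillings of groups acting on hyperbolic spaces}\label{sec:fill}

This section belongs to small cancellation theory over hyperbolic spaces; compare \cite[\S5]{DGO} and \cite[\S4]{AGM09}. Our actions are not geometrically finite and we need additive error terms, so we give proofs.

\subsection{Setting}
Let $Q$ act freely and properly by isometries on a proper geodesic $\delta$-hyperbolic space $Z$ with base point $o$. We consider a finite family $\PP$ of infinite subgroups, with sets $Y_P\subset Z$, of one of two types.
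\begin{enumerate}[(a)]
\item $\PP$ is almost malnormal, and each $Y_P=Po$ is quasiconvex.
\item $Z=\HH$, the family $\PP$ represents the conjugacy classes of rank two cusp groups, and the $Y_P$ are closed horoballs whose translates are disjoint and miss $o$.
\end{enumerate}
Let $\Y$ be the family of all translates of the $Y_P$. In type (b), a point is \emph{exterior} if it lies in the interior of no member of $\Y$. In type (a) all points are exterior.

Let $\pi_Y(z)$ be the set of points of $Y$ nearest to $z$. For points or sets $S,S'$ put $d_Y(S,S')=\diam(\pi_Y(S)\cup\pi_Y(S'))$. This satisfies the triangle inequality. The members of $\Y$ are uniformly quasiconvex and have uniformly bounded coarse intersections; in type (a) the latter follows from properness and almost malnormality. So there is $\theta\ge\max(1,\delta)$ with the following standard properties, for all $Y\ne Y'$ in $\Y$ and $z,z'\in Z$.
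\begin{enumerate}[(P1)]
\item $d_Y(z,z')\le d(z,z')+\theta$ and $\diam\pi_Y(Y')\le\theta$.
\item If $d_Y(z,z')>\theta$, then $[z,z']$ passes within $\theta$ of each point of $\pi_Y(z)\cup\pi_Y(z')$, and
$d(z,z')\ge d(z,Y)+d_Y(z,z')+d(z',Y)-\theta$.
\item $\min\{d_Y(z,Y'),\,d_{Y'}(z,Y)\}\le\theta$.
\item $d_Y(z,u)\le d_Y(z,z')+\theta$ for $u\in[z,z']$. If $S$ is $2\delta$-quasiconvex and $d(S,Y)\ge\theta$, then $\diam\pi_Y(S)\le\theta$.
\end{enumerate}
Of course $d(z,z')\le d(z,Y)+d_Y(z,z')+d(z',Y)$ always holds.

A \emph{filling} is a choice of finite index subgroups $K_P\lhd P$. For $Y=qY_P$ put $K_Y=qK_Pq^{-1}$, and let $K\lhd Q$ be generated by all the $K_Y$. The \emph{depth} $L$ is the infimum of $d(y,ky)$ over $Y\in\Y$, exterior $y\in Y$ and $k\in K_Y\sm\{1\}$. Thus
\begin{equation}\label{eq:depth}
d_Y(x,kx)\ge L\qquad\text{for exterior $x$ and $k\in K_Y\sm\{1\}$.}
\end{equation}
\emph{We assume from now on that $L\ge1000\,\theta$.}

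\subsection{A Greendlinger lemma}
The following proof uses the windmills of \cite{DGO}, with projections used as in \cite{CMM}.

\begin{lemma}\label{lem:green}
For every exterior point $x$ and every $g\in K\sm\{1\}$ there are $Y\in\Y$ and $k\in K_Y\sm\{1\}$ with $d_Y(kx,gx)\le44\theta$.
\end{lemma}

\begin{proof}
We construct an increasing sequence of triples $(J,B,\cA)$. Here $J\le K$, the set $B\ni x$ is $J$-invariant and $2\delta$-quasiconvex, and $\cA\subset\Y$ is $J$-invariant. We require $K_Y\le J$ for $Y\in\cA$, and
\begin{equation}\label{eq:wind}
\diam\pi_Y(B)\le41\theta\qquad\text{for }Y\notin\cA.
\end{equation}
Start with $(1,\{x\},\emptyset)$. Given a triple, let $\mathcal W=\{W\notin\cA:d(W,B)<\theta\}$. Let $J'$ be generated by $J$ and the $K_W$ with $W\in\mathcal W$, and put $\cA'=J'(\cA\cup\mathcal W)$. Let $B'$ be the union of all geodesics with endpoints within distance $1$ of $J'B$. It is $2\delta$-quasiconvex, so only \eqref{eq:wind} needs checking.

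Since $\mathcal W$ is $J$-invariant, each $g\in J'\sm J$ can be written as $k_1\cdots k_mh$, with $m\geq1$, $h\in J$, $k_i\in K_{W_i}\sm\{1\}$, $W_i\in\mathcal W$ and $W_i\ne W_{i+1}$. Put
\[
B_i=k_1\cdots k_iB,\qquad Y_i=k_1\cdots k_{i-1}W_i=k_1\cdots k_iW_i .
\]
Then $Y_i\neq Y_{i+1}$. Both $B_{i-1}$ and $B_i$ come within $\theta$ of $Y_i$, and each projects to a set of diameter at most $41\theta$ in it. Also $d_{Y_i}(B_{i-1},B_i)\ge L$ by \eqref{eq:depth}. We claim that for $z\in B_0=B$ and $z'\in B_m=gB$,
\begin{equation}\label{eq:chain}
d_{Y_i}(z,B_{i-1})\le44\theta,\qquad d_{Y_i}(z',B_i)\le44\theta\qquad(1\le i\le m).
\end{equation}
The first inequality holds for $i=1$. Suppose it holds for some $i<m$. By (P1) we have $d_{Y_i}(Y_{i+1},B_i)\le44\theta$, so $d_{Y_i}(z,Y_{i+1})\ge L-88\theta>\theta$. Then $d_{Y_{i+1}}(z,Y_i)\le\theta$ by (P3), and (P1) gives the inequality for $i+1$. The second inequality is symmetric.

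Now let $Y\notin\cA'$. Every $J'$-translate of $B$ is at distance at least $\theta$ from $Y$, so its projection has diameter at most $\theta$. Hence consecutive terms of the sequence $z,Y_1,\dots,Y_m,z'$ are at $d_Y$-distance at most $7\theta$. By \eqref{eq:chain} we have $d_{Y_i}(z,z')>2\theta$, so (P3) gives $d_Y(z,Y_i)\le\theta$ or $d_Y(z',Y_i)\le\theta$ for each $i$. It follows that $d_Y(z,z')\le9\theta$, and therefore $\diam\pi_Y(J'B)\le9\theta$. For the $1$-neighborhood of $J'B$ the bound is $13\theta$, by (P1). For $B'$ it is $41\theta$, by (P4).

The sets $B$ exhaust $Z$, so the families $\cA$ exhaust $\Y$ and the groups $J$ exhaust $K$. The given $g$ thus lies in $J'\sm J$ at some step. Apply the second inequality in \eqref{eq:chain} with $i=1$ and $z'=gx$.
\end{proof}

\subsection{Geometry of the quotient}

\begin{lemma}\label{lem:hyp}
The space $Z/K$ is Gromov hyperbolic.
\end{lemma}

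\begin{proof}
It suffices to prove a linear isoperimetric inequality for coarse area \cite[III.H.2.9]{BH}. The image of a set $Y$ is bounded in type (a), and is a rank two cusp in type (b). So loops within a bounded distance of such an image satisfy a linear inequality.

Any other loop lifts to a path $c$ from an exterior point $x$ to some $gx$, $g\in K$. Fix $\ell_0$ such that $\ell_0$-local $(1,1)$-quasigeodesics in $Z$ are uniform quasigeodesics. If a subpath of length at most $\ell_0$ can be shortened by $1$, we shorten it, at a bounded cost in area. Otherwise $c$ is a uniform quasigeodesic, and has bounded length if $g=1$. If $g\ne1$, take $Y$ and $k$ from Lemma \ref{lem:green}. By (P2), $c$ has a subpath of length at least $L-O(1)$, lying within $O(1)$ of $Y$, whose endpoints $p,q$ satisfy $d(kp,q)=O(1)$. These constants do not depend on $L$, and we may assume $\theta$ was chosen larger than the stability constant of $c$; then $d(kp,q)\le 50\theta$ and $d(p,q)\geq L-50\theta$. In $Z/K$ we replace this subpath by one of length at most $50\theta$. The cost is linear in the length saved. Induction on the length finishes the proof.
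\end{proof}

Call a pair $(x,y)$ of points of $Z$ \emph{minimal} if $d(x,y)=d(x,Ky)$. Call it \emph{$(E,b)$-reduced} if
\[
d_Y(x,y)\le b\quad\text{and}\quad d_Y(kx,y)\ge E\qquad\text{for all }Y\in\Y,\ k\in K_Y\sm\{1\}.
\]

\begin{lemma}\label{lem:red}
Fix a filling.
\begin{enumerate}
\item There is $b$ such that all minimal pairs of exterior points are $(\frac{L-\theta}2,b)$-reduced.
\item For every $b$ there is $\lambda$ with the following property. If $(x,y)$ is a $(200\theta,b)$-reduced pair of exterior points, then $d(x,y)\le\lambda\, d(x,Ky)+\lambda$, and the image of $[x,y]$ in $Z/K$ lies within $\lambda$ of a geodesic with the same endpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Minimality and (P2) give $d_Y(x,y)\le d_Y(kx,y)+\theta$ for all $k\in K_Y$. This bounds $d_Y(x,y)$, since $K_Y$ acts cocompactly on the exterior points of $Y$. For $k\ne1$ it also gives $L\le d_Y(x,kx)\le2d_Y(kx,y)+\theta$.

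(2) Choose $y'\in Ky$ with $(x,y')$ minimal. After enlarging $b$, this pair is $(200\theta,b)$-reduced too. We move points $u\in[x,y]$ and $u'\in[x,y']$ forward, together with an element $g\in K$. Throughout, $d(gu,u')\le46\theta$, and the pairs $(u,y)$ and $(u',y')$ will be $(197\theta,b+\theta)$-reduced. Start with $u=u'=x$ and $g=1$, and stop when $gy=y'$.

If $gy\ne y'$, Lemma \ref{lem:green} gives $Y$ and $k\in K_Y\sm\{1\}$ with $d_Y(kgy,y')\le44\theta$. We have $d_Y(gu,u')\le47\theta$, while $d_Y(gu,kgy)$ and $d_Y(u',k^{-1}y')$ are at least $197\theta$. Hence
\[
d_Y(u',y')\ge106\theta,\qquad d_Y(gu,gy)\ge106\theta .
\]
By (P2) choose $u_1\in[u,y]$ and $u_1'\in[u',y']$ such that $gu_1$ is within $\theta$ of $\pi_Y(gy)$ and $u_1'$ is within $\theta$ of $\pi_Y(y')$. Then $d(kgu_1,u_1')\le46\theta$, and our new triple is $(u_1,u_1',kg)$.

We check that $(u_1,y)$ is reduced; the same argument applies to $(u_1',y')$. The upper bound follows from (P4). Let $W\in\Y$ and $Y_1=g^{-1}Y$. If $d_W(u_1,y)\le3\theta$, the lower bound at $W$ follows from \eqref{eq:depth}. Otherwise $W\ne Y_1$ and $d_W(Y_1,y)>\theta$, so $d_{Y_1}(W,y)\le\theta$ by (P3). As $d_{Y_1}(x,y)\ge105\theta$ by (P4), we get $d_{Y_1}(x,W)>\theta$. So $d_W(x,Y_1)\le\theta$ and $d_W(x,u_1)\le3\theta$. The lower bound now follows from the one for $(x,y)$.

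Each step advances both points by at least $1$, so there are at most $d(x,y')$ steps. At each step the segments $g[u,u_1]$ and $[u',u_1']$ have corresponding endpoints within $2b+51\theta$ of each other. So do the last segments $g[u,y]$ and $[u',y']$. Their Hausdorff distances and differences in length are thus $O(b+\theta)$, and both assertions follow.
\end{proof}

\section{Proof of Theorem \ref{thm:exotic}(1)}\label{sec:exotic}

Let $\Gamma_0$ be finitely generated and geometrically infinite, hence Zariski dense. Let $\Gamma_1\lhd\Gamma_0$ be any torsion-free subgroup of finite index.

\subsection{Admissible subgroups}
Let $\mathcal C\subset\HH$ be the union of $\Gamma_0o$ and a $\Gamma_0$-invariant family of disjoint closed horoballs, missing $o$, at the rank two parabolic points. A set is \emph{$r$-remote} if its distance from $\mathcal C$ is at least $r$. If $v$ is escaping then $d(\rho_v(t),\mathcal C)\to\infty$, because the projected ray leaves every compact set and rank two cusps have compact boundary.

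For $N\lhd\Gamma_1$ put $\M_N=\HH/N$ and
\[
S_N(v,R)=\{\gamma\in N:\|\gamma v\|\le R\|v\|\}.
\]
We use the same letters for points of $\HH$ and their images in $\M_N$.

\begin{dfn}
A subgroup $N\lhd\Gamma_1$ is \emph{admissible} if $\M_N$ is Gromov hyperbolic, and the injectivity radius of $\M_N$ at $x$ tends to infinity as $d(x,\mathcal C)\to\infty$.
\end{dfn}

The trivial subgroup is admissible. We apply \S\ref{sec:fill} to $Q=\Gamma_1/N$ acting on $Z=\M_N$, and write $N'$ for the preimage of $K$ in $\Gamma_1$. Type (b) is used only for $N=1$, with the horoballs of $\mathcal C$. In both types the members of $\Y$ lie in the image of $\mathcal C$.

\begin{lemma}\label{lem:adm}
If $N$ is admissible, so is $N'$.
\end{lemma}

\begin{proof}
Hyperbolicity is Lemma \ref{lem:hyp}. If $g\in N'\sm N$ and $x\notin\mathcal C$, then Lemma \ref{lem:green} and (P2) give $Y$ with $d(x,gx)\ge d(x,Y)\ge d(x,\mathcal C)$.
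\end{proof}

\begin{lemma}\label{lem:remote}
Let $N$ be admissible. There is $r_0$ such that:
\begin{enumerate}
\item Every $r_0$-remote geodesic of $\HH$ embeds isometrically in $\M_N$.
\item For all $R\ge1$ and $T_0\geq 0$ there is $r_1\ge r_0$ with the following property. For every $T\geq0$, one finite set contains $S_N(v,R)$ for all $v$ such that $\rho_v[T_0,\infty)$ is $r_0$-remote and $\rho_v[T,\infty)$ is $r_1$-remote.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\M_N$ be $\delta$-hyperbolic, with $\delta\geq1$.

(1) For large $r_0$, the image of an $r_0$-remote segment is a $10\delta$-local geodesic. So it is a uniform quasigeodesic and fellow travels a shortest path with the same endpoints. The loop formed by the two paths decomposes into loops of length bounded in terms of $\delta$, based on the remote segment. These are null-homotopic if $r_0$ is large. The two paths are then homotopic geodesics in a hyperbolic manifold, so they coincide.

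(2) Write $\rho=\rho_v$. By (1), $d_{\M_N}(o,\rho(t))\ge t-2T_0$. Let $\gamma\in S_N(v,R)$. By \eqref{eq:bus}, $d(\gamma^{-1}o,\rho(t))\le t+2\log R+1$ for large $t$. The segments from $\rho(t)$ to $o$ and to $\gamma^{-1}o$ thus project to paths with the same endpoints, each minimizing up to $C=2T_0+2\log R+1$. Parametrized from $\rho(t)$, and extended by constants, these paths stay within some $C'=C'(C,\delta)$ of each other.

Choose $r_1$ so that the injectivity radius exceeds $C'+1$ at $r_1$-remote points. By continuity, the two segments in $\HH$ stay within $C'$ of each other until the first reaches $\rho(T)$. Hence $d(o,\gamma^{-1}o)\le2T+C+C'$, which leaves finitely many $\gamma$.
\end{proof}

\subsection{Adding relations}
We first show that long relations do not change a given bounded part of a closed orbit.

\begin{lemma}\label{lem:deep}
Let $N$ be admissible, $\PP$ of type \textup{(a)}, $v$ escaping and $R\ge1$. For all fillings of sufficiently large depth, $S_{N'}(v,R)=S_N(v,R)$.
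\end{lemma}

\begin{proof}
We work in $\M_N$, with constants independent of the filling and of $t$. A tail of $\rho_v$ is a geodesic far from all members of $\Y$. By (P1) and (P4),
\begin{equation}\label{eq:ray}
d_Y(o,\rho_v(t))=O(1)\quad\text{for all }Y\in\Y,\qquad d(o,\rho_v(t))\ge t-O(1).
\end{equation}
Let $z=\rho_v(t)$ and $g\in K\sm\{1\}$. Take $Y$ and $k$ from Lemma \ref{lem:green}, so that $d_Y(ko,go)\le44\theta$. As $d_Y(o,z)=O(1)$, we have $d_Y(go,z)\ge L-O(1)$ and $d_Y(k^{-1}go,z)=O(1)$. The points $go$ and $k^{-1}go$ are equally far from $Y$, so (P2) gives
\begin{equation}\label{eq:short}
d(go,z)\ge d(k^{-1}go,z)+L-O(1).
\end{equation}
Now let $g$ minimize $d(go,z)$ over $K\sm\{1\}$. For large $L$, \eqref{eq:short} forces $g=k$, and then $d(go,z)\ge t+L-O(1)$. By \eqref{eq:bus}, $2\log(\|\gamma v\|/\|v\|)\ge L-O(1)$ for all $\gamma\in N'\sm N$.
\end{proof}

The next lemma splits each point of a bounded part of the orbit into two. It is essential that $F$ is chosen before $O$.

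\begin{lemma}\label{lem:double}
Let $N$ be admissible, $v$ escaping and $R\ge1$. There is a finite set $F\subset N$ such that for every neighborhood $O$ of $v$ there is $w\in[\Gamma_1,\Gamma_1]$ with the following property. For $n\geq1$ put $s=w^{-2n}$, and let $N'$ be generated by $N$ and the $\Gamma_0$-conjugates of $s$. For all sufficiently divisible $n$:
\begin{enumerate}
\item $N'$ comes from a filling along a family of virtually cyclic groups which is independent of $n$. It is admissible, and $s\notin N$.
\item There is an escaping $v'$ with $v',sv'\in O$ and $S_{N'}(v',R)\subset F\cup Fs$.
\end{enumerate}
\end{lemma}

\begin{proof}
After conjugating by $\SU(2)$ and rescaling, $v=e_1$ and $\rho(t):=\rho_v(t)=a_to$. Let $c$ be a constant such that all quadrilaterals in $\HH$, including those with ideal vertices, are $c$-slim. Choose $T_0$ with $\rho[T_0,\infty)$ being $(r_0+2c)$-remote. Take $r_1$ from Lemma \ref{lem:remote}(2) for $2R$ and $T_0$. Choose $T$ with $\rho[T,\infty)$ being $(r_1+2c)$-remote, and let $F$ be the resulting finite set. Given $O$, we may assume that norms of vectors in $O$ differ by a factor of at most $2$.

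\smallskip\noindent\emph{Choice of $w$.}
Let $a_{-t_j}\Gamma_1a_{t_j}\to\Sigma$ as in Lemma \ref{lem:limit}, and fix a small $\eta>0$. There is a loxodromic $\sigma\in[\Sigma,\Sigma]$ whose fixed points lie in $\C\sm\{0\}$ and satisfy $|\sigma^-/\sigma^+-1|<\eta$. Indeed, one may conjugate any loxodromic element of $[\Sigma,\Sigma]$ by a high power of a loxodromic element of $\Sigma$ in general position. Choose $w_j\in[\Gamma_1,\Gamma_1]$ with $a_{-t_j}w_ja_{t_j}\to\sigma$. The translation length of $w_j$ and the distance from $\rho(t_j)$ to its axis stay bounded, whereas $d(\rho(t_j),\mathcal C)\to\infty$.

Fix a large $j$, and put $w=w_j$ and $x=\rho(t_j)$. Then the axis of $w$, the segments $[x,w^nx]$ and the rays $w^n\rho[t_j,\infty)$ are $(r_1+c)$-remote for all $n\in\Z$. The attracting and repelling fixed points $p^\pm$ of $w$ satisfy $|p^+|>1/\eta$ and $|p^-/p^+-1|<\eta$.

Each point $\rho_{w^nv}(t)$ is within $c$ of one of these remote sets, or within $c$ of $\rho[0,t_j]$. In the second case it is within $2c$ of $\rho(t)$. By the choice of $F$,
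\begin{equation}\label{eq:F}
S_N(w^nv,2R)\subset F\qquad(n\in\Z).
\end{equation}
The vectors $(p^\pm,1)$ are eigenvectors of $w$ with eigenvalues $\zeta^{\pm1}$, where $|\zeta|>1$. Their difference is $(p^+-p^-)e_1$. Put $v'=\frac{p^+-p^-}{\zeta^np^+}\,w^ne_1$. As $n\to\infty$,
\[
v'\to(1,\,1/p^+),\qquad sv'\to-(p^-/p^+,\,1/p^+).
\]
Signs do not matter in $V$, so both vectors lie in $O$ if $\eta$ is small and $n$ is large.

\smallskip\noindent\emph{The filling.}
Let $\ell$ be the translation length of $w$. By Lemma \ref{lem:remote}(1), every $\Gamma_0$-conjugate of $w$ translates an isometrically embedded line of $\M_N$ by $\ell$. In particular $s\notin N$. The stabilizer in $Q$ of the pair of endpoints of such a line is virtually cyclic, by properness. These stabilizers form finitely many conjugacy classes, and representatives give a family $\PP$ of type (a). We choose them so that one contains $w$, and let $Y_0$ be its orbit of $o$.

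For sufficiently divisible $n$, the $2n$-th powers of the conjugates of $w$ lying in $P\in\PP$ belong to a fixed normal infinite cyclic subgroup of $P$. They have equal translation lengths, so each generates the same subgroup $K_P\lhd P$. This filling has depth $L\ge2n\ell$ and defines $N'$. Now (1) follows from Lemma \ref{lem:adm}.

\smallskip\noindent\emph{The short vectors.}
We work in $\M_N$, with constants independent of $n$ and $t$. Let $z=w^n\rho(t)$. We claim that
\begin{equation}\label{eq:gap}
d(go,z)\ge t+3n\ell-O(1)\qquad\text{for }g\in K\sm\{1,w^{2n}\}.
\end{equation}
By \eqref{eq:ray}, $d_Y(w^no,z)=O(1)$ for all $Y$, and $d(z,Y_0)\ge t-O(1)$. Since $o$ and $w^no$ lie in $Y_0$, also $d_Y(o,z)=O(1)$ for $Y\ne Y_0$. By (P2),
\begin{equation}\label{eq:powers}
d(w^{2in}o,z)\ge t+|2i-1|\,n\ell-O(1)\qquad(i\in\Z).
\end{equation}
This proves the claim for $g\in K_{Y_0}$. Now let $g$ minimize $d(go,z)$ over $K\sm K_{Y_0}$, and take $Y$ and $k$ from Lemma \ref{lem:green} with $x=o$.

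If $Y\ne Y_0$, then \eqref{eq:short} holds, so $k^{-1}g\in K_{Y_0}$ by minimality. Then \eqref{eq:short} and \eqref{eq:powers} give \eqref{eq:gap}.

If $Y=Y_0$, then $k^{-1}g\ne1$. By Lemma \ref{lem:green} this element moves $o$ by at least $L-O(1)$. Since $d_{Y_0}(o,k^{-1}go)\le44\theta$, it follows that $d(go,Y_0)=d(k^{-1}go,Y_0)\ge L-O(1)$. Moreover $d_{Y_0}(go,z)\ge d(ko,w^no)-O(1)\ge n\ell-O(1)$. So (P2) gives \eqref{eq:gap} again.

In $\HH$ we have $d(o,w^n\rho(t))\le t+n\ell+O(1)$, and $w^n\rho(t)\to[v']$. For large $n$, \eqref{eq:bus} and \eqref{eq:gap} therefore give $S_{N'}(v',R)\subset N\cup Ns$. The vectors $v'$ and $sv'$ are multiples of $w^{\pm n}v$, and $\|v'\|\le2\|sv'\|$. So (2) follows from \eqref{eq:F}.
\end{proof}

\subsection{The limit measure}\label{sub:limit}
Start with any admissible $N_0$ and an escaping $v_0$ of norm $2$. We construct admissible groups $N_0\le N_1\le\cdots$, escaping vectors $v_m$, elements $s_m\in N_m\sm N_{m-1}$, finite sets $F_m\subset N_m$, and compact neighborhoods $O_m$ of $v_m$.

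Given $N_m$ and $v_m$, let $F_m$ be the set provided by Lemma \ref{lem:double} for $R=m+1$. Enlarge it to contain $1$ and, if $m\geq1$, also $F_{m-1}\cup F_{m-1}s_m$. As $[v_m]$ has trivial stabilizer, we can choose $O_m$ so small that:
\begin{enumerate}[(i)]
\item the sets $\gamma O_m$, $\gamma\in F_m$, have diameter at most $2^{-m}$ and have pairwise disjoint images in $\mathbb P^1(\C)$;
\item $O_m\cup s_mO_m\subset O_{m-1}$ if $m\ge1$, and $O_0\subset\{\|u\|\ge1\}$.
\end{enumerate}
Apply Lemma \ref{lem:double} to the interior of $O_m$. It gives $N'$, $s_{m+1}=s$ and $v_{m+1}=v'$. Let $N_{m+1}$ be any admissible group containing $N'$ such that
\begin{equation}\label{eq:step}
S_{N_{m+1}}(v_{m+1},m+1)\subset F_m\cup F_ms_{m+1}.
\end{equation}
Here one may take $N_0=1$ and $N_{m+1}=N'$. Other choices will be made in \S\ref{sec:amenable}.

Let $N=\bigcup_mN_m$. For $m<j$, let $D_{m,j}$ be the set of the $2^{j-m}$ distinct products $s_{m+1}^{\epsilon_{m+1}}\cdots s_j^{\epsilon_j}$ with $\epsilon_i\in\{0,1\}$. Put $C_m=\bigcap_{j>m}D_{m,j}O_j$. Since $D_{0,m}\subset F_m$, conditions (i) and (ii) show that $C_0$ is a Cantor set. It is partitioned into the $2^m$ \emph{cylinders} $\gamma C_m$, $\gamma\in D_{0,m}$, each of diameter at most $2^{-m}$.

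We claim that
\begin{equation}\label{eq:descent}
j>m,\quad\gamma\in N_j,\quad\|\gamma v_j\|\le m-2\quad\Longrightarrow\quad\gamma\in F_mD_{m,j}.
\end{equation}
By \eqref{eq:step}, $\gamma=\gamma's_j^\epsilon$ with $\gamma'\in F_{j-1}$ and $\epsilon\in\{0,1\}$. Both $\gamma v_j$ and $\gamma'v_{j-1}$ lie in $\gamma'O_{j-1}$, so their norms differ by at most $2^{1-j}$. Repeat with $\gamma'$. The norms stay at most $m$, so \eqref{eq:step} applies all the way down to $F_m$. This proves the claim.

Consider the $N_j$-invariant measures
\[
\nu_j=2^{-j}\sum_{\gamma\in N_j}\delta_{\gamma v_j}.
\]
We have $\nu_j(O_0)\ge1$. By \eqref{eq:descent}, $\nu_j\{\|u\|\le m-2\}\le2^{-m}|F_m|$ for $j>m$. So a subsequence converges vaguely to a non-zero $N$-invariant Radon measure $\nu$ on $V$. Again by \eqref{eq:descent},
\begin{equation}\label{eq:supp}
\supp\nu\cap\{\|u\|<m-2\}\subset F_mC_m .
\end{equation}
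In particular $\supp\nu\subset NC_0$, so $\nu(C_0)>0$. By (i), two distinct points of $\supp\nu$ lie in different sets $\gamma O_m$, $\gamma\in F_m$, once $m$ is large. Hence \emph{$\supp\nu$ contains no two distinct proportional vectors}.

Now define
\[
\Gamma=\bigcap_{\gamma\in\Gamma_0}\gamma N\gamma^{-1},\qquad\mu=\nu|_{\Gamma C_0}.
\]
All $\Gamma_0$-conjugates of $s_m$ lie in $N$, so $s_m\in\Gamma$ for every $m$. A $\Gamma$-invariant Radon measure carried by $\Gamma C_0$ therefore gives equal mass to the $2^m$ cylinders of level $m$. So it is unique up to scaling, and it has no atoms. Thus $\mu$ is ergodic and vanishes on every orbit.

It remains to identify the support. Every cylinder has positive mass, so $\supp\nu=NC_0$. By (i) and \eqref{eq:supp}, $C_0$ is open in this set. Every $\Gamma$-orbit in $\Gamma C_0$ meets every cylinder, and hence is dense in $\Gamma C_0$. As $N$ normalizes $\Gamma$, the sets $\gamma\Gamma C_0$, $\gamma\in N$, are relatively open and $\Gamma$-invariant, and all orbits in each of them are dense in it. So they are equal or disjoint. They cover $\supp\nu$, and are therefore closed. Thus $\supp\mu=\Gamma C_0$ is a minimal set, and its translates by distinct scalars in $\C^*/\pm1$ are disjoint. \qed

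\section{Proof of Theorem \ref{thm:exotic}(2)}\label{sec:amenable}

We shall choose a homomorphism $\Gamma_1\to\Z$, and use the freedom in \S\ref{sub:limit} to make its kernel locally finite modulo $N$. The difficulty is to keep the subgroups that we fill quasiconvex in $\M_N$.

\subsection{Two actions}\label{sub:two}
By Thurston's hyperbolization theorem, $\Gamma_1$ has a faithful geometrically finite action on a second copy $\X$ of $\HH$, in which the maximal parabolic subgroups are exactly the rank two cusp groups. This action has infinite covolume, so all finitely generated subgroups are geometrically finite on $\X$; see \cite{Morgan}. We denote a base point of $\X$ by $o$ as well, and write $|\gamma|_Z=d_Z(o,\gamma o)$ for any of our spaces $Z$.

We say that $\Gamma_0$ \emph{admits a Cannon--Thurston map} if the map $\gamma o\mapsto\gamma o$, from the $\Gamma_1$-orbit in $\X$ to the orbit in $\HH$, extends continuously to the limit set. This does not depend on the choices made. The theorems of \cite{Mj,DM} use the boundary relative to all cusps, which is a quotient of the limit set in $\X$ by \cite{Floyd,GP}. We assume from now on that the map exists.

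\subsection{Algebraic fillings}
We say that a statement holds for \emph{deep} fillings if there are finite index subgroups $\dot P\le P$ such that it holds whenever $K_P\le\dot P$ for all $P\in\PP$. If the groups $P$ are residually finite, deep fillings exceed any prescribed depth.

The group $\Gamma_1$ is virtually compact special, by work of Wise \cite{Wise}; see \cite[Theorem 5.30]{AFW}. Such groups are residually finite. If they are also hyperbolic, their cyclic subgroups are virtual retracts \cite{HW}. We shall use the following known results.

\begin{thm}\label{thm:alg}
Let $Q$ be virtually compact special.
\begin{enumerate}
\item \textup{(Wise \cite{Wise}; see also \cite[Theorem 2]{Ein}.)} If $Q$ is hyperbolic relative to $\PP$, then $Q/K$ is hyperbolic and virtually compact special for deep fillings.
\item \textup{(Groves--Manning \cite[Proposition 4.5]{GM}.)} If moreover the groups in $\PP$ are virtually abelian and $H\le Q$ is relatively quasiconvex, then the image of $H$ in $Q/K$ is quasiconvex for deep fillings.
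\item \textup{(Agol--Groves--Manning \cite[Appendix A]{AGM}.)} Let $Q$ be hyperbolic and let $H\le Q$ be infinite and quasiconvex. There is a finite almost malnormal family $\PP_H$ of infinite quasiconvex subgroups, each with a finite index subgroup conjugate into $H$, such that for deep fillings along $\PP_H$ the image of $H$ is quasiconvex and has smaller height.
\end{enumerate}
\end{thm}

The height of a quasiconvex subgroup is a non-negative integer, and it is zero exactly for finite subgroups. Statement (2) is proved in \cite{GM} for long and $H$-wide fillings. Deep fillings are of this kind, because subgroups of finitely generated virtually abelian groups are separable. Recall also that a hyperbolic group is hyperbolic relative to any finite almost malnormal family of quasiconvex subgroups, and that its quasiconvex subgroups are then relatively quasiconvex.

\begin{lemma}\label{lem:phi}
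The group $\Gamma_1$ can be chosen to admit an epimorphism $\varphi:\Gamma_1\to\Z$ whose kernel $\Phi$ has the following properties. It contains all rank two cusp groups. For every finitely generated $J\le\Phi$ there is $\lambda$ with $|\gamma|_\X\le\lambda|\gamma|_{\HH}+\lambda$ for all $\gamma\in J$.
\end{lemma}

\begin{proof}
Choose finitely many elements $c_i\in\Gamma_1$, all loxodromic on $\X$, such that each rank one cusp group and each degenerate end subgroup contains a conjugate of one of them. Take a deep filling of the rank two cusps, and apply \S\ref{sec:fill} to $\X$. The numbers $d_Y(o,c_i^jo)$ are bounded uniformly in $Y$ and $j$. By \eqref{eq:depth} and Lemma \ref{lem:red}(2), each $c_i$ therefore has infinite order in the quotient. By Theorem \ref{thm:alg}(1) it generates a virtual retract there.

Hence there is a finite index subgroup of $\Gamma_1$, normal in $\Gamma_0$, which for each $i$ has a homomorphism to $\Z$ that vanishes on the rank two cusp groups but not on a power of $c_i$. By normality the same holds for each conjugate of $c_i$. These conjugates form finitely many classes under the subgroup. A generic linear combination $\varphi$ of the homomorphisms is thus non-zero on powers of all of them. Rename the subgroup $\Gamma_1$, and rescale $\varphi$ to be onto.

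Let $J\le\Phi$ be finitely generated; we may enlarge it to be non-elementary. It contains no finite index subgroup of a degenerate end subgroup. By tameness and Canary's covering theorem \cite{Canary}, it is geometrically finite on $\HH$. It meets the rank one cusp groups trivially, so it has the same parabolics on $\HH$ as on $\X$. A type-preserving isomorphism of geometrically finite groups induces a quasi-isometry of orbits \cite{Tukia}, and the inequality follows.
\end{proof}

\subsection{Comparing the covers}
Put $\X_N=\X/N$. We identify $Q=\Gamma_1/N$ with its orbits of $o$ in $\M_N$ and in $\X_N$, and write $(x|y)_z$ for the Gromov product.

\begin{dfn}
An admissible $N\le\Phi$ is \emph{strongly admissible} if:
\begin{enumerate}[(S1)]
\item $\X_N$ is Gromov hyperbolic.
\item For every $r$ there is $r'$ such that, for $x,y,z\in Q$, if $(x|y)_z\le r$ in $\M_N$ then $(x|y)_z\le r'$ in $\X_N$.
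\item There is $\lambda$ such that $|\gamma|_{\HH}\le\lambda|\gamma|_{\M_N}+\lambda$ for all $\gamma\in\Gamma_1$ with $|\gamma|_\X=|\gamma|_{\X_N}$.
\end{enumerate}
\end{dfn}

The trivial group is strongly admissible. Indeed, if (S2) failed, two sequences would converge to the same point of $\partial\X$ while their Gromov products in $\HH$ stayed bounded. This is excluded by the Cannon--Thurston map, and it is our only use of that map.

\begin{lemma}\label{lem:strong}
Let $N$ be strongly admissible, and let $\PP$ consist of subgroups of $\Phi/N$. Suppose that $\PP$ is of type \textup{(a)} for both $\M_N$ and $\X_N$, or that $N=1$ and $\PP$ is of type \textup{(b)}. Then $N'$ is strongly admissible for all fillings of sufficiently large depth.
\end{lemma}

\begin{proof}
By properness, the depth is large in one space if and only if it is large in the other. Admissibility and (S1) follow from Lemmas \ref{lem:adm} and \ref{lem:hyp}.

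We first compare projections. Let $x\in Q$, and let $Y$ correspond to the coset $qP$. The projections of $x$ to $Y$ in $\M_N$ and in $\X_N$ are uniformly close to elements $p$ and $p'$ of $qP$, respectively. By (P2), $(x|p')_p$ is bounded in $\M_N$. By (S2) it is bounded in $\X_N$. So in $\X_N$,
\[
d(x,p)+d(p,p')\le d(x,p')+O(1)\le d(x,p)+O(1).
\]
Thus $p^{-1}p'$ lies in a fixed finite set. By properness, for $x,y\in Q$, each of the two versions of $d_Y(x,y)$ is bounded by a function of the other. These functions do not depend on the filling. For large depth, Lemma \ref{lem:red}(1) now shows that a pair in $Q$ which is minimal in one space satisfies the hypothesis of Lemma \ref{lem:red}(2) in the other, with a uniform $b$.

For (S3), suppose $|\gamma|_\X=|\gamma|_{\X_{N'}}$. Then $|\gamma|_\X=|\gamma|_{\X_N}$, and $(1,\gamma)$ is minimal in $\X_N$. So $|\gamma|_{\HH}$ is linearly bounded by $|\gamma|_{\M_N}$, which by Lemma \ref{lem:red}(2) is linearly bounded by $|\gamma|_{\M_{N'}}$.

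For (S2), let $z$ be near a geodesic $[x,y]$ of $\M_{N'}$. Lift the geodesic to $\M_N$, and lift $z$ to a nearby point. The lifted endpoints form a minimal pair. By (S2) for $N$, the lift of $z$ is near the $\X_N$-geodesic between them. By Lemma \ref{lem:red}(2), the image of this geodesic is near a geodesic $[x,y]$ of $\X_{N'}$.
\end{proof}

\begin{lemma}\label{lem:qc}
Let $N$ be strongly admissible, and suppose it contains a finite index subgroup of every rank two cusp group. Then $Q$ is hyperbolic. Every quasiconvex subgroup $P\le Q$ contained in $\Phi/N$ has quasiconvex orbits in both $\X_N$ and $\M_N$.
\end{lemma}

\begin{proof}
The horoballs of $\X$ project to cusps of $\X_N$ whose boundary tori have uniformly bounded diameter. A shortest path between orbit points therefore enters them only to a bounded depth. By geometric finiteness it stays at bounded distance from the orbit. So $Q\to\X_N$ is a quasi-isometric embedding, $Q$ is hyperbolic, and $Po$ is quasiconvex in $\X_N$.

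Given $p\in P$, choose a lift $\gamma\in\Gamma_1$ with $|\gamma|_\X=|p|_{\X_N}$. The geodesic $[o,\gamma o]\subset\X$ stays uniformly close to the orbit of the preimage of $P$, which lies in $\Phi$. Hence $\gamma$ is a product of elements of $\Phi$ with uniformly bounded displacement. These elements generate a finitely generated group $J\le\Phi$ that does not depend on $p$. By Lemma \ref{lem:phi} and (S3), $|p|_{\X_N}$ is linearly bounded by $|p|_{\M_N}$. So $P$ embeds quasi-isometrically in $\M_N$, and its orbits there are quasiconvex.
\end{proof}

\subsection{The tower}\label{sub:tower}
Choose generators $\tau,b_1,\dots,b_k$ of $\Gamma_1$ with $\varphi(\tau)=1$ and $\varphi(b_l)=0$. The groups
\[
H_i=\langle\tau^jb_l\tau^{-j}:|j|\le i,\ 1\le l\le k\rangle
\]
exhaust $\Phi$. The group $\Gamma_1$ is finitely presented. Fix $i_0\geq1$ so that each defining relator is a word in the generators of $H_{i_0}$, and so that $H_{i_0}$ contains a conjugate of each rank two cusp group.

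Let $i\ge i_0$, and let $N\lhd\Gamma_1$ be normally generated by $N\cap H_i$. Comparing presentations, as in \cite{BS}, shows that $\Gamma_1/N$ is an HNN extension of the image of $H_i$, with stable letter $\tau$. If this image is finite, then $\Gamma_1/N$ is virtually free.

Call $N$ \emph{$i$-good} if it satisfies the hypotheses of Lemma \ref{lem:qc}, it is normally generated by $N\cap H_i$, the quotient $\Gamma_1/N$ is virtually compact special, and the image of $H_i$ in it is quasiconvex.

\begin{lemma}\label{lem:kill}
Let $N$ be $i$-good, $v$ escaping and $R\ge1$. There is an $i$-good $\widehat N\ge N$ such that $H_i$ has finite image in $\Gamma_1/\widehat N$ and $S_{\widehat N}(v,R)=S_N(v,R)$.
\end{lemma}

\begin{proof}
Suppose the image $H$ of $H_i$ is infinite, and take $\PP_H$ from Theorem \ref{thm:alg}(3). Its members lie in $\Phi/N$, since $\varphi$ vanishes on finite index subgroups of them. By Lemma \ref{lem:qc}, the family is of type (a) for both spaces. For a deep filling, each $K_P$ is conjugate into $H$. By Lemma \ref{lem:strong} and Theorem \ref{thm:alg}, the group $N'$ is again $i$-good and the height has dropped. By Lemma \ref{lem:deep}, $S_{N'}(v,R)=S_N(v,R)$. After finitely many such steps the height is zero.
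\end{proof}

We now run the construction of \S\ref{sub:limit} so that each $N_m$ is $i_m$-good and $H_{i_m}$ has finite image in $\Gamma_1/N_m$, for some sequence $i_0<i_1<\cdots$.

To start, take the kernel of a deep filling of the rank two cusps, or the trivial group if there are none. The group $H_{i_0}$ is geometrically finite on $\X$, hence relatively quasiconvex. So this kernel is $i_0$-good, by Lemma \ref{lem:strong} and Theorem \ref{thm:alg}(1),(2). Lemma \ref{lem:kill} gives $N_0$.

Suppose $N_m$ is constructed. Then $\Gamma_1/N_m$ is virtually free, so its finitely generated subgroups are quasiconvex. Let $w$ be the element given by Lemma \ref{lem:double}. Its $\Gamma_0$-conjugates lie in $[\Gamma_1,\Gamma_1]\le\Phi$ and form finitely many $\Gamma_1$-conjugacy classes. Choose $i_{m+1}>i_m$ so that $H_{i_{m+1}}$ meets each class. Then choose $n$ so divisible that the filling in Lemma \ref{lem:double} is deep. By Lemmas \ref{lem:qc} and \ref{lem:strong} and Theorem \ref{thm:alg}(1),(2), the group $N'$ is $i_{m+1}$-good. Apply Lemma \ref{lem:kill} to it, with $v=v_{m+1}$ and $R=m+1$. The result is a group $N_{m+1}$ satisfying \eqref{eq:step}.

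In the limit every $H_i$ has finite image in $\Gamma_1/N$, so $\Phi/N$ is locally finite. The group $N$ has finitely many $\Gamma_0$-conjugates. Hence $\Gamma_1/\Gamma$ embeds in a finite product of copies of $\Gamma_1/N$, and is (locally finite)-by-abelian. \qed

\section{Proof of Theorem \ref{thm:free}}\label{sec:free}

Take a singly degenerate closed surface group without parabolics. It admits a Cannon--Thurston map \cite{Mj}. The first step of \S\ref{sub:tower} gives an admissible subgroup $N$ with virtually free quotient. Pass to a finite index subgroup $\Delta\ge N$ such that $\Delta/N$ is free. Then $N\ne1$, and we fix an embedding of $\Delta/N$ in $Q$.

Let $Q$ have $d$ generators. Choose a round disc in the domain of discontinuity of $\Delta$ that is disjoint from its other translates. Let $\Pi$ be a Schottky group pairing $2d$ disjoint closed discs inside it. By Klein's combination theorem, $\Gamma_0=\langle\Delta,\Pi\rangle=\Delta*\Pi$ is a Kleinian group without parabolics. Its quotient manifold is obtained from $\HH/\Delta$ by removing $2d$ half-spaces and gluing their boundaries. In particular, a neighborhood $E$ of the degenerate end of $\HH/\Delta$, with compact frontier and contained in the convex core, embeds in $\HH/\Gamma_0$. Let $\widetilde E$ be its preimage under $\HH\to\HH/\Delta$. Then $\gamma\widetilde E\cap\widetilde E=\emptyset$ for $\gamma\in\Gamma_0\sm\Delta$.

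Map $\Gamma_0$ onto $Q$, using the embedding of $\Delta/N$ and a surjection $\Pi\to Q$. Let $\Gamma$ be the kernel, so that $\Gamma\cap\Delta=N$.

A limit of shortest segments from $o$ to points exiting $E$ is a minimizing ray in $\HH/\Gamma_0$ with a tail in $E$. Lift this tail to $\widetilde E$, and let $\xi=[v]$ be its endpoint. Then $v$ is escaping. Since the ray is minimizing, \eqref{eq:bus} shows that $\Gamma_0v$ is bounded away from $0$.

We claim that $\Gamma v$ has no accumulation point in $V$. Suppose that $\gamma_iv$ converges, with $\gamma_i\in\Gamma$ distinct. The norms $\|\gamma_iv\|$ are bounded, and Busemann functions are $1$-Lipschitz. So \eqref{eq:bus} gives a constant $C$ with
\[
d(\rho_{\gamma_iv}(t),\Gamma_0o)\ge t-C\qquad\text{for all $i$ and $t$.}
\]
The points $\gamma_i\xi$ are distinct and converge. For large $i\ne j$, the geodesic from $\gamma_i\xi$ to $\gamma_j\xi$ is therefore far from $o$, and it lies in a bounded neighborhood of $\rho_{\gamma_iv}\cup\rho_{\gamma_jv}$. Hence it is as far from $\Gamma_0o$ as we like. The same is then true of the geodesic $\alpha$ from $\xi$ to $\gamma\xi$, where $\gamma=\gamma_i^{-1}\gamma_j$.

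It follows that $\alpha$ misses the frontier of $\widetilde E$. It has one end in $\widetilde E$ and the other in $\gamma\widetilde E$, so $\gamma\in\Delta\cap\Gamma=N$. The two ends of $\alpha$ are then asymptotic in $\HH/N$. But $\alpha$ embeds isometrically in $\HH/N$, by Lemma \ref{lem:remote}(1). This contradiction proves the claim.

The counting measure on $\Gamma v$ is thus an ergodic invariant Radon measure. It is non-trivial because $v$ is escaping. Its support is countable, so it is not quasi-invariant under all scalars. \qed

\end{document}
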